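\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\A}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\Z}{{\mathcal Z}}
\newcommand{\fM}{{\mathfrak M}}
\newcommand{\fS}{{\mathfrak S}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fk}{{\mathfrak k}}
\newcommand{\so}{{\mathfrak{so}}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\one}{{\mathbf 1}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Res}{Res}
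\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\sr}{sr}

\begin{document}
\title[Hilbert schemes of noncommutative $K3$ surfaces]
{Varieties of $K3^{[n]}$-type as Hilbert schemes of noncommutative $K3$ surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The derived category of the Hilbert scheme of $n$ points on a $K3$ surface is the
$n$-th symmetric power of the derived category of the surface. We extend this
correspondence to every projective variety $X$ of $K3^{[n]}$-type whose Picard
number is not maximal. We construct a smooth and proper $K3$ category $\A$ and
prove that $\Sym^n\A$ is the derived category of $X$, twisted by an explicit
Brauer class. The twist is trivial for fourfolds.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix $n\geq 2$ and set $r:=2n-2$. Let $X$ be a projective irreducible holomorphic
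symplectic manifold of $K3^{[n]}$-type, that is, a deformation of the Hilbert
scheme $S^{[n]}$ of a $K3$ surface $S$. Let $2\delta$ be the class of the
exceptional divisor of $S^{[n]}$. The image of $\delta$ in $H^2(S^{[n]},\mu_r)$
is preserved by monodromy up to inversion \cite[Sec. 9]{survey}. It thus
determines a pair of classes $\theta^{\pm1}\in H^2(X,\mu_r)$. Choose one of them,
and write $D(X,\theta^k)$ for the dg category of $\theta^k$-twisted perfect
complexes.

If $\A=\Perf(A)$ for a dg algebra $A$, put
$\Sym^n\A:=\Perf(A^{\otimes n}\rtimes\fS_n)$. The derived McKay correspondence
\cite{BKR,haiman} states that $D(S^{[n]})\cong\Sym^nD(S)$. The general $X$ has no
associated $K3$ surface. Our result is that the correspondence survives, once the
surface is allowed to be noncommutative.

\begin{thm}\label{thm-main}
Assume that the Picard number of $X$ is at most $20$. There exists a smooth and
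proper dg category $\A$ over $\CC$ with the following properties.
\begin{enumerate}
\item\label{item-mckay}
There is an equivalence $D(X,\theta^n)\cong\Sym^n\A$.
\item\label{item-K3}
The Serre functor of $\A$ is $[2]$, and $\sum_i\dim HH^i(\A)\,t^i=1+22t^2+t^4$.
\item\label{item-moduli}
There is a functor $F:\A\to D(X,\theta)$ whose left adjoint $L$ satisfies
$LF\cong\bigoplus_{j=0}^{n-1}{\rm id}[2j]$. The objects $E_x:=L(\cO_x)$,
$x\in X$, are simple and pairwise non-isomorphic, and $L$ induces isomorphisms
$T_xX\cong\Ext^1(E_x,E_x)$.
\end{enumerate}
\end{thm}

The proof is given in Section \ref{sec-reconstruction}. When $n=2$ we have
$\theta^n=1$, so the ordinary derived category of $X$ is a symmetric square. The
hypothesis excludes only the countably many $X$ of Picard number $21$, which our
method does not reach.

For the variety of lines on a cubic fourfold, with $\A$ the Kuznetsov component,
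the equivalence (\ref{item-mckay}) was conjectured by Galkin and proven by Kemboi
and Segal \cite{kemboi-segal}. Equivalences of this kind for varieties with a
Lagrangian fibration are studied in
\cite{ADM,bottini-huybrechts,hartlieb-shah}. Zhang conjectured that a natural
twisted derived category of $X$ depends only on the Mukai lattice of $X$, and
proved this under numerical assumptions \cite{zhang}. See \cite{BMS} for a
survey. Theorem \ref{thm-main} places no restriction on the dimension or the
polarization, and no $K3$ category needs to be given in advance. We do not address
the uniqueness of $\A$.

The idea of extracting a $K3$ category from $X$ is due to Markman and Mehrotra
\cite{MM}. The sheaf on $S^{[n]}\times S^{[n]}$ with general fiber
$\Ext^1(I_{Z_1},I_{Z_2})$, whose stability is the subject of \cite{stability},
is a cohomology sheaf of a comonad. They deform this comonad and pass to its
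comodules. We work with the adjoint monad $M$, and parts (\ref{item-K3}) and
(\ref{item-moduli}) build on their construction. The new ingredient is a second
complex $Q$, on $X\times X^n$, which carries the McKay equivalence. The usual McKay
kernel has to be corrected by an autoequivalence and by the twist $\theta^n$ before
its Chern character stays of Hodge type in every direction. We show that $M$ and
$Q$ are rigid and semiregular, the latter equivariantly, and so deform with $X$.
Deforming Fourier--Mukai kernels through their action on Hochschild homology
follows \cite{addington-thomas}. The passage from small deformations to all $X$
uses the density of monodromy orbits, as in \cite{stability}.

\section{Density}\label{sec-density}

Let $\fM$ be a connected component of the moduli space of marked manifolds of
$K3^{[n]}$-type, and let $\Gamma$ be the monodromy group acting on it. The period
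map $P:\fM\to\Omega$ takes $X$ to the oriented real plane $\Pi_X$ underlying
$H^{2,0}(X)\oplus H^{0,2}(X)$. By the Torelli theorem, $X$ is the only point in its
fiber if ${\rm Pic}(X)$ is trivial or generated by an ample class \cite{survey}.

We use Verbitsky's description of orbit closures, in its corrected form
\cite{verbitsky-ergodic}. Suppose that the Picard number of $X$ is at most $20$,
or equivalently that $\Pi_X$ is not rational. Then $P$ maps
$\overline{\Gamma X}$ onto $\overline{\Gamma\Pi_X}$. The latter set is $\Omega$ if
$\Pi_X$ contains no non-zero rational vector. If $\Pi_X$ contains such a vector
$u$, then $\overline{\Gamma\Pi_X}$ contains all positive planes through $u$.

\begin{lem}\label{lem-density}
Consider a property of pairs $(X,\vartheta)$, with $X$ of $K3^{[n]}$-type and
$\vartheta\in H^2(X,\mu_r)$. Assume the following.
\begin{enumerate}
\item[(a)] It holds for $(S^{[n]},\theta)$, for some projective $K3$ surface $S$.
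\item[(b)] If it holds for a projective pair, then it holds for all small
deformations of that pair, projective or not.
\item[(c)] For projective pairs it is invariant under conjugation by $\Aut(\CC)$.
\end{enumerate}
Then, for every projective $X$ of Picard number at most $20$, it holds for
$(X,\theta)$ or for $(X,\theta^{-1})$.
\end{lem}

\begin{proof}
Let $W\subset\fM$ be the interior of the locus where the property holds for one of
$\theta^{\pm1}$. It is $\Gamma$-invariant. By (b) it contains all projective points
of that locus, and so it is non-empty by (a). It suffices to show that
$\overline{\Gamma X}$ meets $W$. This is clear when $\Pi_X$ contains no non-zero
rational vector, because $W$ contains a point with trivial Picard group.

Assume that $\Pi_X$ contains a rational vector $u\neq0$. Polarize $X$, and let $U$
be a smooth connected variety, \'etale over the moduli stack, with a point
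corresponding to $X$. We may assume that $\theta$ extends over the family. All
these data are defined over a countable algebraically closed field $k$.

In a small ball around $X$ in $U$, the periods containing $u$ form a totally real
submanifold of half the real dimension: they are the periods $u+\sqrt{-1}\,y$, with
$y$ real, $(y,y)=(u,u)$, and $y$ orthogonal to $u$ and to the polarization. Every
proper complex analytic subset meets this submanifold in a nowhere dense set. It
therefore contains a $k$-generic point $X'$ of Picard number one, and
$X'\in\overline{\Gamma X}$. The ball also contains a $k$-generic point $X''$ whose
period plane has no non-zero rational vector. We have seen that $X''\in W$. The
points $X'$ and $X''$ are conjugate under $\Aut(\CC/k)$, so $X'\in W$ by (c).
\end{proof}

\section{Two kernels over the Hilbert scheme}\label{sec-kernels}

We regard a $\theta^k$-twisted complex as a complex of weight $k$ on the
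$\mu_r$-gerbe of $\theta$. Its Chern character lies in $H^*(X,\QQ)$ and is locally
constant in families. On $S^{[n]}$ we take the gerbe of $r$-th roots of
$\cO(\delta)$. It carries a line bundle $\cO(\delta/r)$ of weight one.

A \emph{kernel} $K:Y\to Z$ between twisted compact complex manifolds is a perfect
complex on $Y\times Z$, with the twist of $Y$ inverted. Juxtaposition denotes
convolution, $\one$ is the diagonal, and $K^L$, $K^R$ are the adjoint kernels
\cite{CW}. All our manifolds have even dimension and trivial canonical bundle, so
$K^L$ and $K^R$ differ by an even shift. For $\phi\in\Ext^i(K,K)$ set
\[
\sr(\phi):={\rm tr}\big(\phi\circ\exp(-{\rm at}_K)\big)\ \in\
\textstyle\bigoplus_pH^{p+i}(Y\times Z,\Omega^p),
\]
where ${\rm at}_K$ is the Atiyah class. For $i=2$ this is the semiregularity map
of \cite{BF}.

Suppose that $Y$ and $Z$ are projective and untwisted. The correspondence
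$\sr(\phi)\sqrt{\td}$ defines a map $\phi_*:HH_*(Y)\to HH_{*-i}(Z)$, where
$HH_m=\bigoplus_{p-q=m}H^{p,q}$. The identity of $K$ gives the usual map $K_*$.
The assignment $\phi\mapsto\phi_*$ takes horizontal composition to composition, and
on $HH^*(Y)=\Ext^*(\one,\one)$ it is the module structure of Hochschild homology
\cite{caldararu,CW,polishchuk}. This module is free of rank one. The same applies
to our twists of $S^{[n]}$, which are removed by tensoring with powers of
$\cO(\delta/r)$.

The Lie algebra $\fg_0:=\so(H^2(X,\CC))$ acts on $H^*(X,\CC)$ by derivations, and
the action is locally constant in families \cite{LL,verbitsky-cohomology}. It
contains the Hodge operator $p-q$ of every deformation of $X$, and it annihilates
$\td_X$. Contractions with classes in $H^1(TX)$ span the subspace
$H^{0,2}\wedge H^{1,1}$ of $\fg_0$, which generates $\fg_0$ together with its
complex conjugate. Hence a rational class on a power of $X$ is $\fg_0$-invariant if
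and only if it is annihilated by the diagonal action of $H^1(TX)$. Such a class
remains of Hodge type under all deformations of $X$.

Let $h$ span $H^2(\cO_X)$. We view it also as a morphism $\one\to\one[2]$.

\begin{defi}\label{def-pair}
Let $X$ be of $K3^{[n]}$-type, not necessarily projective, and let
$\vartheta\in H^2(X,\mu_r)$. Consider kernels
\[
M:(X,\vartheta)\to(X,\vartheta),\qquad Q:(X,\vartheta^n)\to(X,\vartheta)^n,
\]
and set $N_g:=g_*M^{\boxtimes n}$ for $g\in\fS_n$. We call $(M,Q)$ a
\emph{McKay pair} if the following hold.
\begin{enumerate}
\item[(H1)] The Poincar\'e polynomial of $\Ext^*(\one,M)$ is
$(1+22t^2+t^4)\sum_{j=0}^{n-1}t^{2j}$. The spaces $\Ext^*(M,M)$, $\Ext^*(Q,Q)$, and
$\Ext^*(N_g,N_{g'})$ vanish in odd and in negative degrees. The kernels $M$, $Q$,
$N_g$ are simple, and $\Hom(N_g,N_{g'})=0$ for $g\neq g'$. Moreover,
$M^R\cong M[2-2n]$ and $g_*Q\cong Q$ for all $g$.
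\item[(H2)] There are morphisms $\eta:\one\to M$ and $\mu:MM\to M$ making $M$ a
monad in the derived category, such that the morphisms $\mu\circ(Mh^jM)$ give an
isomorphism $MM\cong\bigoplus_{j=0}^{n-1}M[2j]$.
\item[(H3)] The rank of $M$ is $2-2n$, and the cone $C$ of $\eta$ satisfies
$\Ext^i(\cO_x,C\cO_y)=0$ for all $i\leq0$ and $x,y\in X$.
\item[(H4)] The monad $QQ^L$ is isomorphic to $\bigoplus_gN_g$, with the products
$m_{g,g'}:N_gN_{g'}\to N_{gg'}$ induced by $\mu$. The counit $Q^LQ\to\one$ has a
section.
\item[(H5)] The classes $\ch(M)$ and $\ch(Q)$ are annihilated by $H^1(TX)$. The map
$\sr$ is injective on $\Ext^2(M,M)$ and on $\Ext^2(Q,Q)^{\fS_n}$.
\end{enumerate}
\end{defi}

The action of $\fS_n$ in (H5) is well defined, since $Q$ is simple.

For the rest of this section $S$ is a projective $K3$ surface and $X=S^{[n]}$. Let
$\U$ be the universal ideal sheaf on $S\times X$. Set
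\[
F:=\U\otimes\cO(\delta/r):S\to(X,\theta),\qquad L:=F^L,\qquad M:=FL.
\]
Let $\Phi:D_{\fS_n}(S^n)\to D(X)$ be the McKay equivalence and let
$\Res:D_{\fS_n}(S^n)\to D(S^n)$ be the forgetful functor, with adjoint $\Ind$. An
autoequivalence $\varphi$ of $D(S)$ induces the autoequivalence
$\varphi^{[n]}:=\Phi\varphi^{\boxtimes n}\Phi^{-1}$ of $D(X)$. Let $T$ be the
spherical twist by $\cO_S$. Define
\begin{align*}
G&:=\big(\otimes\,\cO(\delta)\big)\circ T^{[n]}\circ
\big(\otimes\,\cO(-n\delta/r)\big)\ :\ (X,\theta^n)\to X,\\
Q&:=F^{\boxtimes n}\Res\,\Phi^{-1}G.
\end{align*}
The normalization of $\Phi$ is specified in the next proof.

\begin{lem}\label{lem-invariance}
The classes $\ch(M)$ and $\ch(Q)$ are $\fg_0$-invariant.
\end{lem}

\begin{proof}
It suffices to show that $M_*$ and $Q_*$ commute with $\fg_0$.

\emph{Step 1.} Let $\Lambda:=H^*(S,\CC)$, with the Mukai pairing, and let
$v:=(1,0,1-n)$. The transform of $v$ by $\U$ has rank $-r$ and first Chern class
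$\delta$. So $F_*v$ has no component of degree two, which means that $\ch(F)$ is
Markman's normalization of the universal class. Let $\lambda:v^\perp\to H^2(X,\CC)$
be the degree two component of $F_*$. This is Mukai's isometry, given by
\begin{equation}\label{eq-lambda}
\lambda(y)=-y\ \ \mbox{for}\ y\in H^2(S),\qquad \lambda(1,0,n-1)=\delta.
\end{equation}
Markman proved that the normalized class is monodromy invariant, and that on a
subgroup of finite index the monodromy action integrates that of $\fg_0$
\cite{monodromy}, \cite[Sec. 3]{markman-hodge}. Thus $F_*$ is equivariant with
respect to the isomorphism $\so(v^\perp)\cong\fg_0$ induced by $\lambda$. So is its
adjoint $L_*$. This proves the statement for $M$.

\emph{Step 2.} Let $\widetilde H:=\CC\alpha\oplus H^2(X,\CC)\oplus\CC\beta$, where
$\alpha,\beta$ are isotropic, orthogonal to $H^2$, and $(\alpha,\beta)=-1$. The
action of $\fg_0$ extends to $\fg:=\so(\widetilde H)$. Every autoequivalence of
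$D(X)$ normalizes $\fg$ \cite{taelman}. Multiplication by $\exp(\ell)$, for
$\ell\in H^2(X)$, acts on $\fg$ as conjugation by the isometry
\[
B_\ell:\quad \alpha\mapsto\alpha+\ell+\tfrac12(\ell,\ell)\beta,\qquad
y\mapsto y+(\ell,y)\beta,\qquad\beta\mapsto\beta.
\]
Set $\tilde\alpha:=B_{-\delta/2}\alpha$ and
$\tilde\delta:=B_{-\delta/2}\delta=\delta+(n-1)\beta$. Let
$\iota:\Lambda\to\tilde\delta^\perp$ be the isometry
$(a,y,b)\mapsto a\tilde\alpha+y+b\beta$. By \cite[Thm. 7.4]{beckmann},
$\varphi^{[n]}$ acts on $\fg$ as conjugation by the isometry which fixes
$\tilde\delta$ and equals $\iota\varphi_*\iota^{-1}$ on $\tilde\delta^\perp$. We
normalize $\Phi$ so that this holds as stated; tensoring $\Phi$ by $\cO(\delta)$
would replace $B_{-\delta/2}$ by $B_{\delta/2}$.

Set $\rho:=(\Res\,\Phi^{-1})_*:H^*(X)\to\Lambda^{\otimes n}$. We claim that
\begin{equation}\label{eq-rho}
\rho\circ\iota(x)=x\circ\rho\qquad\mbox{for all}\ x\in\so(\Lambda).
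\end{equation}
The solutions $x$ form a Lie subalgebra $\fk$. The kernel of $\Phi$ is built from
the isospectral Hilbert scheme, so it deforms with the complex manifold $S$. Hence
$\fk$ contains the Hodge operators of all small deformations of $S$, and thus
contains $\so(H^2(S))$. The equality
$\rho\varphi^{[n]}_*=\varphi_*^{\otimes n}\rho$ shows that every $\varphi_*$
normalizes $\fk$. Taking for $\varphi$ the tensor product with an ample line
bundle, we see that $\fk$ meets $H^2(S)\wedge H^4(S)$ non-trivially. It contains
this space, which is irreducible under $\so(H^2(S))$. Taking $\varphi=T$, we see
that $\fk$ contains $H^2(S)\wedge H^0(S)$. These subspaces generate
$\so(\Lambda)$, and (\ref{eq-rho}) follows.

\emph{Step 3.} The map $G_*$ acts on $\fg$ as conjugation by
$\gamma:=B_\delta\circ s\circ B_{-n\delta/r}$, where $s$ interchanges
$\tilde\alpha$ with $-\beta$ and fixes $H^2(S)$ and $\tilde\delta$. Clearly
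$\gamma$ fixes $H^2(S)$. Since $(\delta,\delta)=-r$, we have
\[
B_{-n\delta/r}\delta=\tilde\delta+\beta,\qquad
B_\delta\tilde\delta=\tilde\delta-r\beta,\qquad
B_\delta\tilde\alpha=\tilde\alpha+\tilde\delta-(n-1)\beta.
\]
Therefore
\[
\gamma(\delta)=B_\delta(\tilde\delta-\tilde\alpha)=-\tilde\alpha-(n-1)\beta
=-\iota(1,0,n-1).
\]
Comparing with (\ref{eq-lambda}), we find that $\gamma$ restricts to
$-\iota\lambda^{-1}$ on $H^2(X)$. Consequently, the three factors of
$Q_*=F_*^{\otimes n}\rho\,G_*$ are equivariant with respect to isomorphisms
$\fg_0\to\iota(\so(v^\perp))\to\so(v^\perp)\to\fg_0$ whose composition is the
identity.
\end{proof}

Let $w$ span $HH_{-2}(S)=H^{0,2}(S)$. By (\ref{eq-lambda}), the component of $F_*w$
in $H^{0,2}(X)$ is non-zero. Hence
\begin{equation}\label{eq-nonvanishing}
h^jF_*w\neq0\qquad\mbox{for}\ 0\leq j\leq n-1.
\end{equation}

\begin{lem}\label{lem-splitting}
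Let $\epsilon:LF\to\one$ be the counit. The morphisms $\epsilon\circ(Lh^jF)$ give an
isomorphism $LF\cong\bigoplus_{j=0}^{n-1}\one[2j]$.
\end{lem}

\begin{proof}
The two kernels are isomorphic by \cite{addington} and \cite[Thm. 1.1]{MM}. So
$\Ext^*(F,F)=\Ext^*(LF,\one)$ is a free $HH^*(S)$-module with one generator in each
of the degrees $0,2,\dots,2n-2$. We have to show that the classes $h^jF$ form a
basis. If they do not, one of them lies in $\Ext^*(F,F)\cdot HH^{>0}(S)$. But
$HH^{>0}(S)$ annihilates $w$, and this contradicts (\ref{eq-nonvanishing}).
\end{proof}

By adjunction we get, for any two kernels $K,K'$ with target $S$,
\begin{equation}\label{eq-ext}
\Ext^*(FK,FK')=\textstyle\bigoplus_{j=0}^{n-1}h^j\cdot\Ext^{*-2j}(K,K').
\end{equation}
There are analogous formulas for precomposition with $L$, and for
$F^{\boxtimes n}$ and $L^{\boxtimes n}$.

\begin{prop}\label{prop-hilbert}
$(M,Q)$ is a McKay pair on $(S^{[n]},\theta)$.
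\end{prop}

\begin{proof}
If $g\in\fS_n$ has $\ell$ cycles, then on $S^n\times S^n$ the space
$\Ext^i(\one,g_*)$ is the part of degree $2n-i$ of $HH_*(S)^{\otimes\ell}$. It
vanishes unless $i$ is even and $i\geq2(n-\ell)$. Set $R:=\Res\,\Phi^{-1}G$, so
that $Q=F^{\boxtimes n}R$. We have $RR^L=\Res\Ind=\bigoplus_gg_*$, and hence
\[
\Ext^*(R,R)=\textstyle\bigoplus_g\Ext^*(\one,g_*),\qquad
\Ext^*(R,R)^{\fS_n}=HH^*(X).
\]
Also $N_g=F^{\boxtimes n}g_*L^{\boxtimes n}$ and $\Ext^*(\one,M)\cong\Ext^*(F,F)$.
The statements about extension groups in (H1) now follow from (\ref{eq-ext}). The
kernel $Q$ is equivariant by construction, and $M^R=FF^R=M[2-2n]$.

Lemma \ref{lem-splitting} gives (H2). The object $L\cO_x$ is $I_x^\vee[2n]$, where
$I_x$ is the ideal sheaf corresponding to $x$. The map
$\Ext^i(\cO_x,\cO_y)\to\Ext^i(L\cO_x,L\cO_y)$ is thus bijective for $i\leq0$. It is
injective for $i=1$, being the Kodaira--Spencer map when $x=y$. Since
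$\chi(I_y,I_x)=2-2n$, we get (H3). The formula for $RR^L$ gives the first half of
(H4). The second half holds because the counits of $LF$ and of $\Ind\Res$ both have
sections. In view of Lemma \ref{lem-invariance}, only the injectivity statements in
(H5) remain.

By (\ref{eq-ext}), an element $\phi\in\Ext^2(M,M)$ has the form
$c_1\,hM+c_2\,Mh+F\xi L$, with $c_i\in\CC$ and $\xi\in HH^2(S)$. Assume that
$\sr(\phi)=0$. Then
\[
c_1\,hF_*L_*+c_2\,F_*L_*h+F_*\xi_*L_*=0.
\]
As $L_*F_*=n$, the map $F_*$ is injective and $L_*$ is surjective. Since
$HH_{\pm4}(S)=0$, only the first term contributes to the component
$HH_{-2}(X)\to HH_{-4}(X)$. So $c_1=0$, by (\ref{eq-nonvanishing}). Only the second
term contributes to $HH_4(X)\to HH_2(X)$. There $L_*h$ is non-zero, being adjoint
to $hF_*:HH_{-2}(S)\to HH_{-4}(X)$. So $c_2=0$. Then $\xi_*=0$, and $\xi=0$.

Similarly, an invariant element of $\Ext^2(Q,Q)$ has the form
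$c\,(h_1+\dots+h_n)Q+Q\xi$, where $h_i$ is pulled back from the $i$-th factor and
$\xi\in HH^2(X)$. Assume that $\sr$ annihilates it. The invariant class
$w^{\otimes n}$ is in the image of $R_*$, since $RR^L=\bigoplus g_*$. Write
$w^{\otimes n}=R_*z$, where $z$ spans $HH_{-2n}(X)$. We have $\xi_*z=0$ for degree
reasons, while $(\sum h_i)(F_*w)^{\otimes n}\neq0$ by (\ref{eq-nonvanishing}).
Hence $c=0$ and $Q_*\xi_*=0$. By Serre duality $HH^*(X)$ is a Frobenius algebra with
socle $HH^{4n}(X)$. If $\xi$ were non-zero, $z$ would therefore lie in the image of
$\xi_*$. This is impossible, as $Q_*z\neq0$.
\end{proof}

\section{Deformation of the kernels and reconstruction of the category}
\label{sec-reconstruction}

Let $(X,\vartheta)$ be a projective pair, and let $(B,0)$ be the Kuranishi space of
$X$. It is a ball, which we shrink as needed. The gerbe of $\vartheta$ extends over
the Kuranishi family. Let $\Z\to B$ be a fiber power of this family of gerbes, and
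let $\Sigma$ be a group of permutations of the factors.

\begin{prop}\label{prop-extension}
Let $K$ be a simple perfect complex on $\Z_0$ with $\Ext^i(K,K)=0$ for $i<0$ and for
$i=1$. Assume that $g_*K\cong K$ for all $g\in\Sigma$, that $\ch(K)$ remains of
Hodge type over $B$, and that $\sr$ is injective on $\Ext^2(K,K)^\Sigma$. Then $K$
extends to a perfect complex on $\Z$ over a neighborhood of $0$.
\end{prop}

We postpone the proof to Section \ref{sec-extension}.

\begin{lem}\label{lem-open}
If a projective pair $(X,\vartheta)$ admits a McKay pair, then so do all its small
deformations.
\end{lem}

\begin{proof}
Extend $M$ and $Q$ over $B$ by Proposition \ref{prop-extension}, and extend $h$.
Convolutions and adjoints may be formed relative to $B$, compatibly with base
change.

Given two relative kernels $K,K'$, the direct image of $R{\mathcal H}om(K,K')$ is a
perfect complex on $B$ which commutes with base change. If $\Ext^*(K_0,K'_0)$
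vanishes in odd degrees, then a minimal model of this complex has zero
differential. In that case the spaces $\Ext^i(K_b,K'_b)$ form vector bundles near
$0$, and all morphisms extend. An extension of an isomorphism is an isomorphism
near $0$. This proves (H1) for nearby fibers.

For $0\leq k\leq3$, the space $\Ext^*(M_0^k,M_0)$ is even and is one-dimensional in
degree zero, by (H1) and (H2). Extend $\eta$ and $\mu$, and rescale $\mu$ by a unit
so that $\mu\circ(\eta M)={\rm id}$. There are functions $c,c'$ on $B$ with
\[
\mu\circ(M\eta)=c\cdot{\rm id},\qquad \mu\circ(M\mu)=c'\,\mu\circ(\mu M).
\]
Precomposing with $\eta$ and with $\eta\eta\eta$, respectively, gives $c=c'=1$. So
(H2) persists. Condition (H3) persists by semicontinuity. So does (H5), since
$\fg_0$-invariance is a topological condition and injectivity of a map of vector
bundles is open.

The space $\Ext^*(\one,Q_0^LQ_0)$ is an even shift of $\Ext^*(Q_0,Q_0)$. The section
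of the counit thus extends to a morphism whose composition with the counit is
invertible. Hence the counit has a section near $0$.

Finally, the isomorphism $Q_0Q_0^L\cong\bigoplus N_{g,0}$ extends to an isomorphism
of kernels, by (H1). By (H1) and (H2), the space $\Hom(N_gN_{g'},N_{g''})$ vanishes
unless $g''=gg'$, in which case it is spanned by $m_{g,g'}$. The product of $QQ^L$
is therefore given by $c(g,g')\,m_{g,g'}$, for functions $c(g,g')$ with value $1$ at
$0$. Associativity says that $c$ is a $2$-cocycle of $\fS_n$. Its logarithm takes
values in a complex vector space, and so it is a coboundary. After rescaling the
summands the two products agree, and then so do their units. This proves (H4).
\end{proof}

We need to pass from monads in a derived category to homotopy coherent ones.

\begin{lem}\label{lem-coherence}
Let $N$ be an object of a stable monoidal $\infty$-category with
$\Ext^i(N^k,N)=0$ for all $i<0$ and $k\geq0$. Every unital associative product on
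$N$ in the homotopy category lifts to an $E_1$-algebra structure, uniquely up to
equivalence.
\end{lem}

\begin{proof}
An $E_1$-structure is a map from the associative planar operad to the endomorphism
operad $k\mapsto{\rm Map}(N^k,N)$. By hypothesis these mapping spaces are homotopy
discrete. So the endomorphism operad is equivalent to the one formed in the
homotopy category.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
On a projective variety, Definition \ref{def-pair} is purely algebraic, by GAGA.
The existence of a McKay pair is thus invariant under $\Aut(\CC)$. By Proposition
\ref{prop-hilbert} and Lemmas \ref{lem-open} and \ref{lem-density}, there is a McKay
pair $(M,Q)$ on $(X,\theta)$ or on $(X,\theta^{-1})$. The statement of the theorem
for one of these classes implies it for the other, by passing to opposite
categories. So we may assume that the pair is defined on $(X,\theta)$.

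\emph{Step 1: the category.} Let $\cC$ be the $\infty$-category of all
$\theta$-twisted quasi-coherent complexes. Kernels embed fully faithfully in the
category of continuous $\CC$-linear functors \cite{BFN}. For $k\geq1$, the kernel
$M^k$ is a sum of shifts $M[2j]$ with $j\geq0$. So Lemma \ref{lem-coherence} applies,
by (H1), and makes $M$ a monad on $\cC$. Let $\widehat\A$ be its category of modules,
$F:\widehat\A\to\cC$ the forgetful functor, and $L$ the free module functor. Then
$F$ is continuous and conservative, and $FL=M$.

If $V$ is a compact generator of $\cC$, then $LV$ is a compact generator of
$\widehat\A$. Its endomorphism algebra $A=R\Hom(V,MV)$ has finite dimensional
cohomology. Thus the subcategory $\A=\Perf(A)$ of compact objects is proper, and $F$
maps it to $D(X,\theta)$.

\emph{Step 2: the equivalence.} Consider the two functors
\[
F^{\boxtimes n}\Res:\ {\rm Mod}(A^{\otimes n}\rtimes\fS_n)\to\cC^{\otimes n},
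\qquad Q:\ D_{qc}(X,\theta^n)\to\cC^{\otimes n}.
\]
Both are continuous and have left adjoints. The first is conservative because its
left adjoint takes $V^{\boxtimes n}$ to a generator. The second is conservative
because $\one$ is a summand of $Q^LQ$. So both are monadic, by the Barr--Beck
theorem \cite[Thm. 4.7.3.5]{lurie}.

The monad of the first is $N:=\bigoplus_gN_g$, with the products $m_{g,g'}$. By (H4)
it is isomorphic to $QQ^L$ in the homotopy category. For $k\geq1$ the kernel $N^k$
is a sum of shifts $N_g[2j]$ with $j\geq0$, and $\Ext^*(\one,N)\cong\Ext^*(Q,Q)$.
Lemma \ref{lem-coherence} therefore applies to $N$, and the two monads are
equivalent. Hence so are their categories of modules. Restricting to compact
objects we obtain part (\ref{item-mckay}).

\emph{Step 3: smoothness.} The algebra $A^{\otimes n}\rtimes\fS_n$ is smooth, by
Step 2. It is free of finite rank over $A^{\otimes n}$ on either side, and contains
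$A^{\otimes n}$ as a bimodule summand. So $A^{\otimes n}$ is smooth. Since $A$ is
proper, restriction to the first factor takes perfect $A^{\otimes n}$-bimodules to
perfect $A$-bimodules. It takes the diagonal bimodule to a non-empty sum of shifts
of $A$. Thus $A$ is smooth.

\emph{Step 4: the remaining properties.} Consider the morphism
$LF\to\bigoplus_{j=0}^{n-1}\one[2j]$ with components $\epsilon\circ(Lh^jF)$. By (H2)
it becomes an isomorphism after composing with $F$ on the left and $L$ on the right.
As $F$ is conservative and the image of $L$ generates, it is an isomorphism. We get
\[
\Ext^*(\one,M)\cong\Ext^*(F,F)\cong\Ext^*(LF,\one)\cong
\textstyle\bigoplus_{j=0}^{n-1}HH^{*-2j}(\A),
\]
and (H1) yields the dimensions of $HH^*(\A)$.

Let $\mathsf S$ be the Serre functor of $\A$. Then $F^R=\mathsf SL[-2n]$, and the
isomorphism $M^R\cong M[2-2n]$ reads $F\mathsf SL\cong FL[2]$. Composing with $L$ and
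$F$ gives
\[
\textstyle\bigoplus_{i,j=0}^{n-1}\mathsf S[2i+2j]\ \cong\
\bigoplus_{i,j=0}^{n-1}\one[2i+2j+2].
\]
Perfect $A$-bimodules form a Krull--Schmidt category, in which $\one$ and
$\mathsf S$ are indecomposable because $HH^0(\A)=\CC$. Hence $\mathsf S$ is a shift
of $\one$, and comparing the extreme terms gives $\mathsf S\cong\one[2]$. This
proves part (\ref{item-K3}).

We have $\Ext^*(E_x,E_y)=\Ext^*(\cO_x,M\cO_y)$. By (H3), the map
$\Ext^i(\cO_x,\cO_y)\to\Ext^i(E_x,E_y)$ is bijective for $i\leq0$ and injective for
$i=1$. So the $E_x$ are simple, pairwise non-isomorphic, and have no negative
extensions. Serre duality and the equality $\chi(E_x,E_x)=2-2n$ give
$\dim\Ext^1(E_x,E_x)=2n$. This proves part (\ref{item-moduli}).
\end{proof}

\section{Proof of Proposition \ref{prop-extension}}\label{sec-extension}

Let $\mathfrak m$ be the maximal ideal of $0\in B$, and let $\Z_{(k)}$ be the
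restriction of $\Z$ to $\cO_B/\mathfrak m^k$. It is algebraic, since $X$ is
projective.

\begin{lem}\label{lem-formal}
Every extension of $K$ to $\Z_{(k)}$ extends to $\Z_{(k+1)}$.
\end{lem}

\begin{proof}
The obstruction is a class
$o\in\Ext^2(K,K)\otimes\mathfrak m^k/\mathfrak m^{k+1}$. Since $\Ext^1(K,K)=0$, the
given extension is unique up to isomorphism. It is thus isomorphic to its translates
under $\Sigma$, and $o$ is $\Sigma$-invariant. The semiregularity theorem states
that $\sr(o)$ vanishes if the horizontal lift of each $\ch_p(K)$ stays in the $p$-th
step of the Hodge filtration. It is due to Buchweitz and Flenner for sheaves
\cite{BF}, and to Pridham for perfect complexes, including those twisted by a
$\mu_r$-gerbe \cite{pridham}. Our hypotheses therefore give $\sr(o)=0$, and so
$o=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-extension}]
We prove convergence by Kuranishi's method. Represent $K$ by a bounded complex
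$(V^\bullet,d)$ of twisted vector bundles, and choose connections compatible with
their holomorphic structures. Trivialize $\Z$ differentiably over $B$, in such a way
that the complex structure of the fiber depends holomorphically on $b\in B$.
Identify the $(0,*)$-forms on $\Z_b$ with those on $\Z_0$ by projection. Let $D_b$
be the sum of $d$ and the $(0,1)$-part of the connection on $\Z_b$. It depends
holomorphically on $b$. Its square is an element of the graded algebra
\[
\mathcal L^\bullet:=A^{0,*}(\Z_0,\End V^\bullet),
\]
and $D_0^2=0$. The differential $\partial:=[D_0,\cdot\,]$ makes $\mathcal L^\bullet$
an elliptic complex computing $\Ext^*(K,K)$. Choose metrics, and let $\partial^*$ and
$\mathsf G$ be the adjoint and Green operators.

For $a\in\mathcal L^1$ we have $(D_b+a)^2=\partial a+q(b,a)$, where
\[
q(b,a):=D_b^2+[D_b-D_0,a]+a^2.
\]
Consider the equation $a=-\partial^*\mathsf G\,q(b,a)$ in a Sobolev completion of
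high order. The implicit function theorem yields a unique small solution $a(b)$,
holomorphic in $b$, with $a(0)=0$. It satisfies $\partial^*a=0$ and
$\partial^*(\partial a+q(b,a))=0$. This system is elliptic for small $b$, so $a$ is
smooth.

The curvature $\Theta(b):=(D_b+a(b))^2$ satisfies
\[
\partial^*\Theta=0,\qquad [D_b+a(b),\Theta]=0.
\]
Suppose that $\Theta\neq0$, and let $\Theta_k$ be the first non-zero homogeneous term
of its Taylor series. The two equations show that $\Theta_k$ is harmonic. Modulo
$\mathfrak m^k$ the operator $D_b+a(b)$ defines an extension of $K$ to $\Z_{(k)}$,
and $\Theta_k$ represents the obstruction to extending it to $\Z_{(k+1)}$. By Lemma
\ref{lem-formal} we get $\Theta_k=0$, which is a contradiction.

Thus $\bar\partial_B+D_b+a(b)$ is a flat antiholomorphic superconnection on $\Z$ over
a neighborhood of $0$. Locally, such a superconnection is gauge equivalent to the
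Dolbeault complex of a bounded complex of holomorphic vector bundles
\cite[Sec. 4]{block}. It therefore defines a perfect complex, whose restriction to
$\Z_0$ is $K$.
\end{proof}

\end{document}
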